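\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathscr{I}}

\begin{document}
\title{Maximal Entropy and the Surface Tension of Hives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hive is a function on the triangular lattice which is concave on every unit rhombus. The growth rate of the volume of the set of hives with periodic Hessian of mean $s$ defines a convex function $\sigma(s)$, called the surface tension. We show that $\sigma$ is strictly convex and continuously differentiable. Strict convexity was left open in the work of Narayanan and of Narayanan and Sheffield. We also show that for each $s$ there is exactly one Gibbs measure of maximal entropy, that it has trivial tail, and that it is the local limit of uniformly random periodic hives. It follows that these hives have a quadratic scaling limit for every $s$. The proof involves independent joinings and uniform conditional distributions, which are used in symbolic dynamics to count measures of relative maximal entropy.
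\end{abstract}

\section{Introduction}
For random surfaces governed by a convex function of nearest-neighbour differences, the surface tension is strictly convex. This was shown by Cohn, Kenyon and Propp~\cite{ckp} for domino tilings and by Sheffield~\cite{shef} in great generality, and it is the reason such surfaces have a deterministic shape at large scales. We consider a model in which the constraints fall on second differences. A \textsf{hive} is a real function on the triangular lattice such that, in each unit rhombus, the sum of the values at the obtuse vertices is at least the sum at the acute vertices.

Hives come from the work of Knutson and Tao~\cite{kt1}. Integer hives on a triangle with given boundary values are counted by Littlewood--Richardson coefficients. The volume of the polytope of real hives gives, up to an explicit factor, the probability density for the spectrum of a sum of two independent unitarily invariant Hermitian matrices with given spectra~\cite{kt2}. The surface tension $\sigma$ of hives, a function of the three components of the mean Hessian, was introduced by Narayanan~\cite{nar}. Narayanan and Sheffield~\cite{ns} expressed in terms of $\sigma$ the large deviations of random hives and of the spectrum of a sum of two random matrices.

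The Brunn--Minkowski inequality shows that $\sigma$ is convex. Whether it is strictly convex was left open in~\cite{nar,ns} and, to our knowledge, has remained open. Concentration has so far been obtained by other means in special cases. Narayanan~\cite{nar} proved it for periodic hives under conditions on the mean Hessian $s=(s_0,s_1,s_2)$, which hold for instance when $s_0=s_1\le s_2$. Narayanan, Sheffield and Tao~\cite{nst} proved it for GUE boundary conditions, and the limit in that case was identified in~\cite{nar2}. Bounds on $\sigma$ are given in~\cite{gn}. The cluster swapping method of~\cite{shef} is not available, since the maximum and the minimum of two hives need not be hives.

In this paper we prove that $\sigma$ is strictly convex and continuously differentiable on its whole domain. We show that for each $s$ the Hessian of a uniformly random periodic hive converges locally to a measure with trivial tail, and that this is the only Gibbs measure of maximal entropy with mean $s$. Concentration around a quadratic follows for every $s$, although without the power saving which~\cite{nar} obtains in its special cases.

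Our use of independent joinings and uniform conditional distributions follows the argument by which Allahbakhshi and Quas~\cite{aq}, building on Petersen, Quas and Shin~\cite{pqs}, bound the number of measures of relative maximal entropy in a fibre of a factor code. They divide the fibre into transition classes and record the symbols through which a point can be routed. They then join two maximal measures independently over the base, and use the uniform conditional distribution property (see also~\cite{bs,lr}) to compare the two samples after rerouting. Here the fibre is the set of invariant measures with mean Hessian $s$, and two Hessians are in the same class if the hives differ at finitely many vertices. A class is routable through an edge if some finite modification makes the inequality at that edge, and no other, an equality. We show that two independently chosen classes are routable through the same edges. This gives a zero-one law, and an explicit rerouting along a lattice line shows that the probability is one.

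Hives cannot be spliced as symbolic sequences can, so we average them instead. For this we use Knothe's coupling~\cite{knothe}, along which entropy is concave as in McCann's displacement convexity~\cite{mccann}, and the equality case of the Brunn--Minkowski inequality. The plan of deducing strict convexity from a coupling of two entropy maximizers is that of~\cite{shef}.

\section{Background}
We realize the triangular lattice as $\Z^2$, with $a_0=(1,0)$, $a_1=(0,1)$ and $a_2=(-1,-1)$. An \textsf{edge of type $i$} is a pair $e=\{v,v+a_i\}$, and the set of all edges is denoted by $E$. If $\{i,j,k\}=\{0,1,2\}$, the \textsf{rhombus} of $e$ is $R(e)=\{v,\,v+a_i,\,v-a_j,\,v-a_k\}$, and we put
$$\Delta_e h=h(v)+h(v+a_i)-h(v-a_j)-h(v-a_k).$$
Thus $h$ is a hive when $\Delta h\ge0$. Distinct edges have distinct rhombi, and two points of a rhombus differ by at most 2 in each coordinate. Cyclic permutation of the $a_i$ is a symmetry of the lattice.

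Given $s\in(0,\infty)^3$, we also write $s$ for the function on $E$ equal to $s_i$ on edges of type $i$. Let $\T_n=(\Z/n\Z)^2$ and
$$P_n(s)=\{g:\T_n\to\R\ \colon\ g(0)=0,\ s+\Delta g\ge0\}\subseteq\R^{n^2-1}.$$
If $q$ is a quadratic with $\Delta q=s$, then $g\in P_n(s)$ corresponds to the hive $q+g$. Writing $|\cdot|$ for volume, the \textsf{surface tension} is
$$\sigma(s)=-F(s),\qquad F(s)=\lim_{n\to\infty}n^{-2}\log|P_n(s)|.$$
Requiring $g$ to have mean zero instead, as in~\cite{nar}, changes the volume only by a factor $n$. Throughout, $C$ denotes a constant depending only on $s$, which may change from line to line.

\begin{fact}\label{fact:lip}
For every function $g$ and vertex $v$,
\begin{equation}\label{eq:second}
2g(v)-g(v+a_0)-g(v-a_0)=\Delta_{\{v,v+a_1\}}g+\Delta_{\{v,v-a_2\}}g,
\end{equation}
and similarly in the other two directions. If $g\in P_n(s)$ then $|g(v+a_i)-g(v)|\le Cn$.
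\end{fact}
The bound holds because the first differences along a line of $\T_n$ sum to zero and, by~\eqref{eq:second}, increase by at most $C$ at each step. So $P_n(s)$ is a compact polytope, and $0$ is an interior point.

We use two standard results. Differential entropy is denoted by $H$.

\begin{thm}\cite[Theorem 7.1.1]{schneider}\label{thm:bm}
If $K,K'\subseteq\R^N$ are compact convex sets with nonempty interior, then $|\frac12(K+K')|\ge\sqrt{|K||K'|}$, with equality only if $K'$ is a translate of $K$.
\end{thm}

\begin{lem}\cite{borell,bp}\label{lem:lc}
Affine images and conditional distributions of the uniform measure on a convex body are log-concave. A weak limit of log-concave laws on $\R$ is a point mass or has a log-concave density. If $\xi\ge0$ has a log-concave density $p$ and mean $m$, then $\E\xi^2\le2m^2$ and $p(0+)\le1/m$.
\end{lem}

Let $\Omega=(0,\infty)^E$, with the product topology. For finite $B\subseteq\Z^2$ we identify $\R^B$ with the functions supported in $B$. For $X\in\Omega$ define
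$$K_B(X)=\{\psi\in\R^B\colon X+\Delta\psi\ge0\},\qquad \Phi_B(X)=\log|K_B(X)|.$$
For $X,Y\in\Omega$ define the \textsf{deficit}
$$\delta_B(X,Y)=\Phi_B\left(\tfrac{X+Y}2\right)-\tfrac12\Phi_B(X)-\tfrac12\Phi_B(Y).$$
A \textsf{box} is a translate of some $B_L=[1,L]^2\cap\Z^2$, and we write $\Phi_L$ for $\Phi_{B_L}$.

\begin{lem}\label{lem:K}
Let $B$ be finite and nonempty.
\begin{enumerate}[(a)]
\item $K_B(X)$ is a compact polytope with $0$ in its interior. It depends continuously on finitely many coordinates of $X$.
\item $\Phi_B$ is continuous and concave, so $\delta_B\ge0$. If $\delta_B(X,Y)=0$ then $K_B(Y)$ is a translate of $K_B(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
Only the edges whose rhombi meet $B$ matter. For $\psi\in K_B(X)$ the numbers $\Delta_e\psi$ over these edges are bounded below and sum to zero, so they are bounded. If $\Delta\psi=0$ then $\psi$ is affine, hence zero. So $K_B(X)$ is bounded. If $Y\ge cX$ on these edges then $K_B(Y)\supseteq cK_B(X)$, which gives continuity. Part (b) follows from Theorem~\ref{thm:bm} and the inclusion $\frac12(K_B(X)+K_B(Y))\subseteq K_B(\frac{X+Y}2)$.
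\end{proof}

\section{Maximal measures and uniform distribution}
Let $g$ be uniformly distributed on $P_n(s)$, and let $X^{(n)}=s+\Delta g$, regarded as a periodic element of $\Omega$. The linear map $g\mapsto g(\cdot+v)-g(v)$ preserves $P_n(s)$, so the law of $X^{(n)}$ is translation invariant. Since $\Delta g$ sums to zero over the edges of each type, $\E X^{(n)}=s$.

The existence of $F$ is due to Narayanan~\cite{nar}. We need it together with an estimate for boxes, and prove both at once.

\begin{prop}\label{prop:limit}
The limit $F(s)$ exists and is finite. For $L\ge2$,
$$L^2F(s)-CL\le\liminf_{n\to\infty}\E\,\Phi_L(X^{(n)})\le\Phi_L(s)\le L^2F(s)+CL\log L.$$
In particular $F$ is concave, and $F(cs)=F(s)+\log c$ for $c>0$.
\end{prop}
\begin{proof}
Let $k=\lfloor n/(L+2)\rfloor$. Place in $\T_n$ the $k^2$ boxes $B_L+(L+2)(p,q)$, $0\le p,q<k$, and let $G$ be the complement of their union. Then $0\in G$, and no rhombus meets two of the boxes. As $n\to\infty$ we have $n^2/k^2\to(L+2)^2$ and $|G|/k^2\to4L+4$.

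Let $\psi$ vanish on $G$ and belong to $K_B(s)$ on each box $B$. Let $u$ be supported in $G\setminus\{0\}$ with $|u|\le\frac14\min s_i$. Both lie in $P_n(s)$, and hence so does $(1-1/L)\psi+u/L$. Computing the volume of the set of these functions gives
\begin{equation}\label{eq:upper}
k^2\Phi_L(s)\le\log|P_n(s)|+C|G|\log L+2k^2L.
\end{equation}

Now let $g$ be uniform on $P_n(s)$. Given $g_G$, its restrictions to the boxes are independent and uniform, so
$$\log|P_n(s)|=H(g_G)+k^2\,\E\,\Phi_L(X^{(n)}).$$
The set $G$ is a union of lattice triangles, any two of which are joined by a chain of triangles in $G$ with consecutive ones sharing an edge. We may therefore list the vertices of $G$, beginning with a triangle containing $0$, so that each later vertex $v$ lies in a rhombus $R(e)$ whose other vertices come earlier. Given the earlier values, $g(v)$ is $\pm X^{(n)}_e$ plus a constant. A nonnegative variable of mean $s_e$ has entropy at most $1+\log s_e$. By Fact~\ref{fact:lip} the first triangle contributes at most $C\log n$. Hence
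\begin{equation}\label{eq:lower}
\log|P_n(s)|\le k^2\,\E\,\Phi_L(X^{(n)})+C|G|+C\log n.
\end{equation}

Jensen's inequality gives $\E\,\Phi_L(X^{(n)})\le\Phi_L(s)$. So~\eqref{eq:upper} and~\eqref{eq:lower} place the upper and lower limits of $n^{-2}\log|P_n(s)|$ within $C(\log L)/L$ of $\Phi_L(s)/(L+2)^2$. Letting $L\to\infty$ shows that $F(s)$ exists, and the stated inequalities follow. The last assertions pass to $F$ from $L^{-2}\Phi_L$.
\end{proof}

\begin{defn}\label{defn:max}
To \textsf{resample} $X\in\Omega$ in a finite set $B$ is to replace it by $X+\Delta\psi$, with $\psi$ uniform on $K_B(X)$. A probability measure on $\Omega$ has \textsf{uniform conditional distributions}, or is a Gibbs measure, if it is preserved by resampling in every finite set. A \textsf{maximal measure over $s$} is a translation invariant Gibbs measure $\mu$ with $\E_\mu X=s$ and
$$\lim_{L\to\infty}L^{-2}\,\E_\mu\Phi_L(X)=F(s).$$
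\end{defn}
The left side is the entropy per site of $\mu$. By Jensen's inequality and Proposition~\ref{prop:limit}, no measure with mean $s$ can give a value larger than $F(s)$.

\begin{thm}\label{thm:exist}
The laws of the $X^{(n)}$ are tight on $\Omega$, and every limit point is a maximal measure over $s$.
\end{thm}
\begin{proof}
Each $X^{(n)}_e$ is log-concave with mean $s_e$. By Lemma~\ref{lem:lc} the second moments are bounded, and every limit of its law has mean $s_e$ and no atom at $0$. This gives tightness. A limit point $\mu$ is translation invariant and has mean $s$.

Fix a finite set $B$ and a bounded continuous function $\varphi$ of finitely many coordinates. For large $n$, resampling in $B$ does not change $\E\varphi(X^{(n)})$, because the conditional distributions of the uniform measure on $P_n(s)$ are uniform. The average of $\varphi$ after resampling is again bounded and continuous, by Lemma~\ref{lem:K}(a). So $\mu$ is a Gibbs measure.

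Finally, $\Phi_L$ is continuous and lies below an affine function of finitely many coordinates. Fatou's lemma and Proposition~\ref{prop:limit} give $\E_\mu\Phi_L\ge L^2F(s)-CL$.
\end{proof}

\section{Classes and routable edges}
We now introduce the analogues of the transition classes and routable blocks of~\cite{aq}.

\begin{defn}
Given $X,Y\in\Omega$, write $X\sim_BY$ if $Y=X+\Delta\psi$ for some $\psi\in\R^B$. Say $X$ and $Y$ are in the same \textsf{class} if $X\sim_BY$ for some finite $B$. Let $\I_B$ be the $\sigma$-algebra of Borel sets which are saturated under $\sim_B$, and let $\I=\bigcap_B\I_B$.
\end{defn}
The $\sigma$-algebra $\I$ is translation invariant and contains the usual tail $\sigma$-algebra. The law of the result of resampling $X$ in $B$ depends only on the $\sim_B$-class of $X$ and is carried by that class. For a Gibbs measure, it is therefore the conditional law given $\I_B$.

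\begin{defn}
Say $X\in\Omega$ is \textsf{routable through} the edge $e$ \textsf{in} $B$ if there is $\psi\in\R^B$ with
$$X_e+\Delta_e\psi=0,\qquad X_f+\Delta_f\psi>0\quad\text{for all }f\ne e.$$
Denote the set of such $X$ by $A_e^B$, and let $A_e=\bigcup_BA_e^B$.
\end{defn}
The set $A_e^B$ is Borel, being determined by a $\sigma$-compact subset of finitely many coordinates. It belongs to $\I_B$ and increases with $B$. Hence $A_e\in\I$.

\begin{lem}\label{lem:translate}
Suppose $K_B(Y)=K_B(X)+w$, $R(e)\subseteq B$ and $X\in A_e^B$. Then $Y\in A_e^B$ and $Y_e+\Delta_ew=X_e$.
\end{lem}
\begin{proof}
Let $\psi$ route $X$ through $e$. Near $\psi$ the polytope $K_B(X)$ coincides with a half-space whose inner normal is $\Delta_e$, so the same is true of $K_B(Y)$ near $\psi+w$. As $\psi+w$ is a boundary point, $Y_f+\Delta_f(\psi+w)=0$ for at least one edge $f$. Any such $f$ defines a supporting hyperplane at $\psi+w$, so on $\R^B$ the form $\Delta_f$ is a positive multiple of $\Delta_e$. This forces $R(f)\supseteq R(e)$, that is, $f=e$. Thus $\psi+w$ routes $Y$ through $e$, and $Y_e+\Delta_e(\psi+w)=0=X_e+\Delta_e\psi$.
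\end{proof}

\begin{prop}\label{prop:route}
Let $\mu$ be a translation invariant probability measure on $\Omega$. Then $\mu(A_e)>0$ for every edge $e$.
\end{prop}
\begin{proof}
By symmetry we may suppose that $e$ has type $0$. Since there are countably many edges, it suffices to show that almost every $X$ is routable through some edge of type $0$. We do this in two stages.

\smallskip\noindent\textbf{Stage 1.} We claim that almost surely there is a finitely supported $\psi^*$ such that $X+\Delta\psi^*$ is positive on all edges of types 1 and 2, and negative on some edge of type 0.

Take $\psi^*(x,0)=\theta(x)$, with $\psi^*$ zero off this row. A rhombus of type 1 or 2 which meets the row does so in two adjacent points $(x-1,0)$ and $(x,0)$, carrying opposite signs. On the corresponding edge, $\Delta\psi^*=\pm(\theta(x)-\theta(x-1))$. There are four such edges for each $x$. Let $m(x)$ be the smallest value of $X$ on them. The sequence $m$ is stationary and positive, so almost surely
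$$\sum_{x\le0}m(x)=\sum_{x\ge1}m(x)=\infty.$$
We can therefore choose a finitely supported $\theta$ with $|\theta(x)-\theta(x-1)|<m(x)$ for all $x$ and with $\theta(0)$ as large as we like. On the edge $\{(0,1),(1,1)\}$, which has type 0, we have $\Delta\psi^*=-\theta(0)$. The claim follows.

\smallskip\noindent\textbf{Stage 2.} Let $E_0$ be the finite set of edges whose rhombi meet the support of $\psi^*$, and let $B$ be the union of these rhombi. If $\psi\in\R^B$ is close enough to $\psi^*$, then $X+\Delta\psi$ is still negative somewhere, and is positive except on edges of type 0 in $E_0$. For distinct $f,f'\in E_0$ the equation $X_f\Delta_{f'}\psi=X_{f'}\Delta_f\psi$ defines a proper subspace of $\R^B$. Choose $\psi$ outside all these subspaces.

Let $\tau\in(0,1)$ be the first time at which $X+\tau\Delta\psi$ vanishes on some edge. That edge has type 0 and lies in $E_0$, and it is unique by the choice of $\psi$. So $\tau\psi$ routes $X$ through it.
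\end{proof}

The following example shows that some such use of the geometry of hives is necessary.

\begin{ex}
Add a fourth family of constraints, $2g(v)-g(v+a_0)-g(v-a_0)\ge-s_3$. By~\eqref{eq:second} they are redundant when $s_3>s_1+s_2$. In that range no configuration is routable through them, and the surface tension does not depend on $s_3$. So it is not strictly convex.
\end{ex}

\section{Uniqueness of the maximal measure}
The goal of this section is the following theorem.

\begin{thm}\label{thm:main}
\begin{enumerate}[(a)]
\item The surface tension $\sigma$ is strictly convex on $(0,\infty)^3$.
\item For each $s$ there is exactly one maximal measure $\mu_s$ over $s$. It is trivial on $\I$, and $X^{(n)}$ converges to $\mu_s$ in distribution.
\item The surface tension is continuously differentiable.
\end{enumerate}
\end{thm}

We begin by showing that a small deficit in a large set forces small deficits in its parts.

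\begin{lem}\label{lem:split}
Let $b_1,\dots,b_r$ be subsets of a finite set $B$, no two of which meet a common rhombus. For $X,Y\in\Omega$ there is a coupling $(\psi,\chi)$ of the uniform measures on $K_B(X)$ and $K_B(Y)$, depending measurably on $(X,Y)$, such that
$$\sum_{j=1}^r\E\,\delta_{b_j}(X+\Delta\psi,\,Y+\Delta\chi)\le\delta_B(X,Y).$$
\end{lem}
\begin{proof}
Number the points of $B$ so that those of $D=B\setminus\bigcup_jb_j$ come first. Let $U_1,U_2,\dots$ be independent and uniform on $(0,1)$. Generate $\psi$ by letting $\psi_p$ be the $U_p$-quantile of its conditional law given $\psi_1,\dots,\psi_{p-1}$. Generate $\chi$ in the same way from the same variables $U_p$. This is Knothe's coupling. Let $M=\frac12(\psi+\chi)$.

The conditional laws have log-concave densities, so their quantile functions are strictly increasing and absolutely continuous. A law with such a quantile function $Q$ has entropy $\int_0^1\log Q'$. Given $U_{<p}=(U_1,\dots,U_{p-1})$, the quantile function of $M_p$ is the average of those of $\psi_p$ and $\chi_p$. Also $M_{<p}$ is a function of $U_{<p}$, while $\psi_{<p}$ and $\chi_{<p}$ each determine $U_{<p}$. By concavity of the logarithm,
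$$H(M_p\mid M_{<p})\ge H(M_p\mid U_{<p})\ge\tfrac12H(\psi_p\mid\psi_{<p})+\tfrac12H(\chi_p\mid\chi_{<p}).$$
Summing over $D$ gives
\begin{equation}\label{eq:knothe}
H(M_D)\ge\tfrac12H(\psi_D)+\tfrac12H(\chi_D).
\end{equation}

Given $\psi_D$, the restrictions of $\psi$ to the sets $b_j$ are independent and uniform. Hence
\begin{equation}\label{eq:chain}
\Phi_B(X)=H(\psi_D)+\sum_j\E\,\Phi_{b_j}(X+\Delta\psi),
\end{equation}
and likewise for $Y$ and $\chi$. All terms are finite, since each is bounded above and the sum is finite.

Let $Z=\frac12(X+Y)$. Keep $M_D$ and choose the remaining coordinates uniformly, subject to the result lying in $K_B(Z)$. The entropy of this random point is at most $\Phi_B(Z)$, so
\begin{equation}\label{eq:mid}
\Phi_B(Z)\ge H(M_D)+\sum_j\E\,\Phi_{b_j}(Z+\Delta M).
\end{equation}
Subtract from~\eqref{eq:mid} the average of the two identities~\eqref{eq:chain}, and apply~\eqref{eq:knothe}.
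\end{proof}

The next result plays the part of the theorem on independent joinings in~\cite{aq}. It says that the classes of two maximal measures can be chosen independently, and the two samples can still be made to agree wherever they are routable.

\begin{prop}\label{prop:couple}
Suppose $2F(\frac{s+t}2)=F(s)+F(t)$, and let $\mu$ and $\nu$ be maximal measures over $s$ and $t$. For each box $B$ there is a coupling $(X,Y)$ of $\mu$ and $\nu$ with the following properties.
\begin{enumerate}[(a)]
\item $\PP(X\in A,\,Y\in A')=\mu(A)\nu(A')$ for all $A,A'\in\I$.
\item Almost surely, for every $e$ with $R(e)\subseteq B$, we have $X\in A_e^B$ if and only if $Y\in A_e^B$, and in that case $X_e=Y_e$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with $X$ and $Y$ independent. By Jensen's inequality, Proposition~\ref{prop:limit} and maximality,
$$\E\,\delta_{B_L}(X,Y)\le\Phi_L\left(\tfrac{s+t}2\right)-\tfrac12\E_\mu\Phi_L-\tfrac12\E_\nu\Phi_L=o(L^2).$$
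Let $\ell$ be the side of $B$. The box $B_L$ contains $\lfloor L/(\ell+2)\rfloor^2$ translates $b_j$ of $B$, no two of which meet a common rhombus. Resample $X$ and $Y$ in $B_L$ using the coupling of Lemma~\ref{lem:split}. Their laws are still $\mu$ and $\nu$, because these measures have uniform conditional distributions. Their classes are unchanged, so (a) holds. For some $j$ the expectation of $\delta_{b_j}$ is now $o(1)$ as $L\to\infty$. Translating $b_j$ to $B$, we obtain couplings $\rho_L$ of $\mu$ and $\nu$ which satisfy (a) and have $\int\delta_B\,d\rho_L\to0$.

Let $\rho$ be a weak limit of a subsequence. Since $\delta_B$ is continuous and nonnegative, it vanishes $\rho$-almost everywhere. The marginals are fixed, so approximating indicators in $L^1(\mu)$ and $L^1(\nu)$ by bounded continuous functions shows that $\rho_L(A\times A')\to\rho(A\times A')$ along the subsequence, for all Borel sets $A,A'$. Hence $\rho$ satisfies (a).

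Let $(X,Y)$ have law $\rho$. By Lemma~\ref{lem:K}(b) we have $K_B(Y)=K_B(X)+w$, where $w$ is the difference of the barycentres. Choose $\psi$ uniformly in $K_B(X)$, and replace $(X,Y)$ by
$$\big(X+\Delta\psi,\ Y+\Delta(\psi+w)\big).$$
Each coordinate has been resampled in $B$. So the marginals, property (a) and membership of the sets $A_e^B$ are unchanged. Property (b) now follows from Lemma~\ref{lem:translate}, applied in both directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
Let $s,t,\mu,\nu$ be as in Proposition~\ref{prop:couple}, and fix an edge $e$. For a box $B\supseteq R(e)$, the coupling gives
$$\mu(A_e)\big(1-\nu(A_e)\big)=\PP(X\in A_e,\,Y\notin A_e)\le\mu(A_e\setminus A_e^B).$$
The right side tends to zero as $B$ increases to $\Z^2$. Since $\mu(A_e)>0$ by Proposition~\ref{prop:route}, we get $\nu(A_e)=1$. By symmetry $\mu(A_e)=1$. For any finite set $S$ of edges and all large $B$, it follows that
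\begin{equation}\label{eq:agree}
\PP(X_S\ne Y_S)\le\sum_{e\in S}\big(1-\mu(A_e^B)\big),
\end{equation}
and this tends to zero as $B$ increases to $\Z^2$. Hence $\mu=\nu$, and taking means gives $s=t$.

Maximal measures exist over every point, by Theorem~\ref{thm:exist}. We have thus shown that $2F(\frac{s+t}2)=F(s)+F(t)$ only when $s=t$. As $F$ is concave, this proves (a). Taking $s=t$ shows that the maximal measure $\mu_s$ is unique, and Theorem~\ref{thm:exist} then gives the convergence of $X^{(n)}$.

Finally let $A\in\I$ and $\varepsilon>0$. Choose a set $A'$ depending on a finite set $S$ of edges, with $\mu_s(A\triangle A')<\varepsilon$. The coupling of $\mu_s$ with itself gives
$$\mu_s(A)\big(1-\mu_s(A)\big)=\PP(X\in A,\,Y\notin A)\le2\varepsilon+\PP(X_S\ne Y_S).$$
By~\eqref{eq:agree}, $\mu_s(A)$ is $0$ or $1$.
\end{proof}

Differentiability is a consequence of the triviality of $\I$.

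\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $\partial_i^+$ denote the right partial derivative. Every supergradient $\lambda$ of $F$ at $s$ satisfies $\lambda_i\ge\partial_i^+F(s)$. It also satisfies $\lambda\cdot s=1$, because $F(cs)=F(s)+\log c$. It is therefore enough to prove
\begin{equation}\label{eq:euler}
\sum_is_i\,\partial_i^+F(s)\ge1.
\end{equation}
Indeed the supergradient is then unique, and a differentiable concave function is continuously differentiable.

Let $1_i$ be the indicator of the edges of type $i$, and let $\tau>0$. Use the boxes and the set $G$ from the proof of Proposition~\ref{prop:limit}. We bound $|P_n(s+\tau1_i)|$ from below by counting only those functions which agree on $G$ with an element of $P_n(s)$. Jensen's inequality then gives
$$\log|P_n(s+\tau1_i)|-\log|P_n(s)|\ge k^2\,\E\big[\Phi_L(X^{(n)}+\tau1_i)-\Phi_L(X^{(n)})\big].$$
The integrand is continuous and nonnegative. Let $n\to\infty$, divide by $\tau$ and let $\tau\to0$, using Fatou's lemma each time. Directional derivatives of a concave function are superadditive in the direction. So, writing $\lambda_e(X)\ge0$ for the right derivative of $\Phi_L$ with respect to $X_e$, we obtain
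\begin{equation}\label{eq:pressure}
(L+2)^2\sum_is_i\,\partial_i^+F(s)\ge\sum_{R(e)\subseteq B_L}s_e\,\E_{\mu_s}\lambda_e .
\end{equation}

Let $K=K_{B_L}(X)$, let $\bar\psi$ be its barycentre, and put
$$\bar X_e=X_e+\Delta_e\bar\psi=\E_{\mu_s}(X_e\mid\I_{B_L}).$$
For a facet $J$ of $K$, let $c_J$ be the area of $J$ times the distance from $\bar\psi$ to the hyperplane of $J$, divided by $|K|$. Cutting $K$ into cones with apex $\bar\psi$ shows that $\sum_Jc_J=L^2$. Lemma~\ref{lem:lc}, applied to the distance from a uniform point of $K$ to that hyperplane, shows that $c_J\le1$.

Suppose $R(e)\subseteq B_L$. If $e$ defines a facet $J$, then no other edge defines $J$, and $\lambda_e\bar X_e=c_J$. Otherwise $\lambda_e=0$. At most $CL$ facets come from edges whose rhombi are not contained in $B_L$. Therefore
$$\sum_{R(e)\subseteq B_L}\lambda_e\bar X_e\ge L^2-CL,$$
and each term is at most 1. The latter bound gives $s_e\lambda_e\ge\lambda_e\bar X_e-|\bar X_e-s_e|/s_e$.

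We always have $\E|\bar X_e-s_e|\le2s_e$. By the reverse martingale theorem and the triviality of $\I$, this expectation tends to zero as the distance from $e$ to the complement of $B_L$ grows. So the right side of~\eqref{eq:pressure} is at least $L^2-o(L^2)$, and~\eqref{eq:euler} follows.
\end{proof}

We end by showing that the random hive $q+g$ has the quadratic $q$ as its scaling limit.

\begin{cor}\label{cor:shape}
Let $s\in(0,\infty)^3$, and let $g$ be uniform on $P_n(s)$. Then $n^{-2}\max|g|\to0$ in probability.
\end{cor}
\begin{proof}
Let $d(x)=g(x+1,0)-g(x,0)$. By~\eqref{eq:second}, the differences $d(x-1)-d(x)$ are the translates along $a_0$ of a fixed linear function of $X^{(n)}-s$. The measure $\mu_s$ has trivial tail, so it is ergodic under translation by $a_0$. Given $\varepsilon>0$, Theorem~\ref{thm:main}(b) and the bound on second moments therefore provide $r$ such that $\E|d(r)-d(0)|\le\varepsilon r$ for all large $n$. By stationarity,
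$$\E|d(x)-d(0)|\le\varepsilon n+Cr\qquad(0\le x<n).$$
These $n$ values of $d$ sum to zero, so $\E|d(0)|=o(n)$. The same holds in the direction $a_1$. Since $g(0)=0$, it follows that $\E|g(v)|=o(n^2)$ uniformly in $v$.

By Fact~\ref{fact:lip}, if $\max|g|\ge\varepsilon n^2$ then the average of $|g|$ over $\T_n$ is at least $cn^2$, where $c>0$ depends only on $\varepsilon$ and $s$. Markov's inequality completes the proof.
\end{proof}

\section{Open Questions}
A continuum hive on a triangle is a concave function whose three rhombus second derivatives are nonnegative measures. Let $s(x)$ be the vector of densities of their absolutely continuous parts. The large deviation principle of~\cite{ns} leads to the problem of minimizing $\int\sigma(s(x))\,dx$ with given boundary values.

The average of two minimizers is a competitor. So, when the minimum is finite, Theorem~\ref{thm:main}(a) shows that all minimizers have the same density $s(x)$ almost everywhere. In particular at most one of them has an absolutely continuous Hessian. This does not control the singular parts, and we have not proved a limit shape theorem for general boundary values. We expect the following to hold.

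\begin{conj}
For given boundary values, if the minimum of $\int\sigma(s(x))\,dx$ over continuum hives is finite, then it is attained by only one hive.
\end{conj}

It would also be interesting to find the rate of decay of correlations for $\mu_s$, and with it the true order of $\max|g|$ in Corollary~\ref{cor:shape}.

\end{document}
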